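\documentclass[12pt,leqno,a4paper]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{hyperref}

\newtheorem{Th}{Theorem}[section]
\newtheorem{Prop}[Th]{Proposition}
\newtheorem{Lemma}[Th]{Lemma}
\newtheorem{Cor}[Th]{Corollary}

\newcommand{\beq}{\begin{equation}}
\newcommand{\eeq}{\end{equation}}
\newcommand{\cm}{\mathcal{M}}
\newcommand{\ov}{\overline}
\newcommand{\un}{\underline}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\U}{\mathbb{U}}
\newcommand{\bS}{\mathbb{S}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\vep}{\varepsilon}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\Log}{\operatorname{Log}}
\newcommand{\lio}{\boldsymbol{\lambda}}
\newcommand{\mob}{\boldsymbol{\mu}}

\title{Uniform means, unique ergodicity and entropy of multiplicative functions}
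\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We classify the multiplicative functions $f$ bounded by~1 according to their behaviour on all long intervals. Either $|f|$ has mean zero, or $f$ is $n^{it}$ times a uniform limit of Toeplitz multiplicative functions, or there is $c>0$ such that $f$ has correlation at least $c$ with every linear phase on intervals of every length. In particular, the Liouville and M\"obius functions have a fixed bias on arbitrarily long intervals. We deduce versions of the theorems of Hal\'asz and Daboussi for uniform (Banach) means, and we determine all $f$ that generate a uniquely ergodic subshift. We also compute the topological entropy of every pretentious function. Finally, we show that moderately aperiodic functions are strongly aperiodic, which answers two questions of Kasjan, Klurman and Lema\'nczyk. All results are unconditional.
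\end{abstract}

\section*{Introduction}
\subsection{Multiplicative functions and their subshifts}
Let $\U$ be the closed unit disc, $\bS$ the unit circle and $e(x)=e^{2\pi ix}$. We write $\cm$ for the class of multiplicative functions $f:\N\to\U$ with $f(1)=1$. The letter $p$ always denotes a prime. Set
$$\D(f,g;X)^2=\sum_{p\le X}\frac{1-\re f(p)\ov{g(p)}}p,\qquad \D(f,g)=\D(f,g;\infty).$$
A function $f\in\cm$ is {\em pretentious} if $\D(f,\chi\cdot n^{it})<\infty$ for some Dirichlet character $\chi$ and some $t\in\R$. Otherwise it is {\em aperiodic}, which is the same as having mean zero on every infinite arithmetic progression \cite{DD}. Following \cite{KKL}, we call $f$ {\em trivial} if $\sum_p(1-|f(p)|)/p=\infty$, that is, if the mean $M(|f|)$ is zero. Trivial functions are aperiodic.

The dynamical approach to classifying $\cm$ attaches to $f$ the subshift $X_f\subset\U^{\Z}$ of all limit points of $S^nf$ as $n\to+\infty$, where $S$ is the left shift.\footnote{This does not depend on how $f$ is extended to $\Z$. Passing from the forward orbit closure to its limit set changes neither the invariant measures nor the entropy.} The {\em Furstenberg systems} of $f$ are the invariant measures on $X_f$ that record the statistics of $f$ on initial intervals $[1,N_k]$. For pretentious functions they were described in \cite{FLR}. Kasjan, Klurman and Lema\'nczyk \cite{KKL} showed that a pretentious function has a single Furstenberg system precisely when it is Besicovitch rationally almost periodic (RAP). They also showed that the Toeplitz\footnote{A sequence is {\em Toeplitz} if each $n$ lies in an infinite arithmetic progression on which the sequence is constant.} multiplicative functions are exactly the Dirichlet characters altered at the powers of finitely many primes. These have the stronger property that $X_f$ is uniquely ergodic.

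Furstenberg systems describe typical intervals. The subshift, with all of its invariant measures, describes all intervals, and less is known about it. For the Liouville function $\lio$, the Chowla conjecture predicts that $X_{\lio}$ is the full shift. It is known that all sign patterns of length four occur \cite{TT} and that the number of patterns grows superpolynomially \cite{MRTTZ}. It follows from \cite{Fr} that $X_{\lio}$ is not uniquely ergodic, and from \cite{FH1,FH2} that it cannot have both zero entropy and countably many ergodic measures. However, we have not found in the literature an unconditional proof that
\beq\label{e:bias}
\sup_{m\ge0}\frac1H\Big|\sum_{h=1}^H\lio(m+h)\Big|\ \text{ does not tend to $0$ as }H\to\infty.
\eeq
The two-point Chowla theorems \cite{Tao,OAI} do not suffice for this. Indeed, the Rudin--Shapiro sequence has vanishing two-point correlations, and its averages tend to zero uniformly.

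\subsection{Main aim of the paper}
We determine which functions in $\cm$ behave regularly on all long intervals. Among the non-trivial functions, with no assumption of pretentiousness, the outcome is:\footnote{A sequence $f$ is {\em Weyl RAP} if for each $\vep>0$ there is a periodic $f_\vep$ with $\limsup_{H}\sup_m\frac1H\sum_{h\le H}|f(m+h)-f_\vep(m+h)|<\vep$. Keeping only $m=0$ gives the definition of Besicovitch RAP.}
\beq\label{e:map}
\begin{array}{c}
\text{Toeplitz}\ \subsetneq\ \text{almost Toeplitz}\ =\ \text{Weyl RAP}\ =\ \text{uniquely ergodic}\ =\\
\text{countably many ergodic measures}\ \subsetneq\ \text{Besicovitch RAP}.
\end{array}
\eeq
Here we call $g\in\cm$ {\em almost Toeplitz} if, for some Dirichlet character $\chi$,
\beq\label{e:AT}
\sum_p\ \sup_{k\ge1}\,|g(p^k)-\chi(p^k)|<\infty.
\eeq
Conditions of this kind go back to de Bruijn's work on uniformly almost periodic multiplicative functions \cite{dB}. The two inclusions in \eqref{e:map} are strict because of $\prod_{p|n}(1-p^{-2})$ and $\mob^2$, respectively, where $\mob$ is the M\"obius function.

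\subsubsection{A trichotomy. Uniform theorems of Hal\'asz and Daboussi}
A sequence $(a_n)$ has {\em uniform mean} $\ell$ if $\frac1H\sum_{h=1}^Ha_{m+h}\to\ell$ uniformly in $m\ge0$. For $\theta\in\R$, put\footnote{The limit exists, see \eqref{e:bH}.}
$$\beta_f(\theta)=\lim_{H\to\infty}\ \sup_{m\ge0}\ \frac1H\Big|\sum_{h=1}^Hf(m+h)e(h\theta)\Big|.$$

\begin{Th}\label{t:main}
Every $f\in\cm$ satisfies exactly one of the following conditions:
\begin{enumerate}
\item[(a)] $f$ is trivial;
\item[(b)] $f(n)=n^{it}g(n)$, where $t\in\R$ and $g$ is almost Toeplitz;
\item[(c)] $\inf_{\theta\in\R}\beta_f(\theta)>0$.
\end{enumerate}
In case (a), $|f|$ has uniform mean zero. In case (b), $\beta_f(\theta)=0$ for every irrational $\theta$. In case (c), there is no $\theta$ for which $f(n)e(n\theta)$ has a uniform mean.
\end{Th}

Non-trivial aperiodic functions must fall under (c). This gives \eqref{e:bias}, at all frequencies at once.

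\begin{Cor}\label{c:liouville}
Let $f\in\cm$ be non-trivial and aperiodic, for instance $f=\lio$ or $f=\mob$. There is $c>0$ such that, for every $\theta\in\R$ and every $H\ge1$, infinitely many $m$ satisfy
$$\Big|\sum_{h=1}^Hf(m+h)e(h\theta)\Big|\ge cH.$$
\end{Cor}

Hal\'asz's theorem tells which $f\in\cm$ have a mean. Daboussi's theorem says that $f(n)e(n\theta)$ has mean zero whenever $\theta$ is irrational (see \cite{DD}). Their uniform counterparts are as follows.

\begin{Cor}\label{c:halasz}
Let $f\in\cm$ be non-trivial.
\begin{enumerate}
\item[(i)] $f$ has a uniform mean if and only if $f=n^{it}g$ with $g$ almost Toeplitz, and $t=0$ or $M(g)=0$.
\item[(ii)] For an irrational $\theta$, the sequence $f(n)e(n\theta)$ has a uniform mean if and only if $f=n^{it}g$ with $g$ almost Toeplitz.
\end{enumerate}
\end{Cor}

\subsubsection{Multiplicative functions with one invariant measure}
Apart from trivial functions and uniform limits, the Toeplitz functions of \cite{KKL} account for all uniquely ergodic examples.

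\begin{Th}\label{t:UE}
For $f\in\cm$, the following are equivalent:
\begin{enumerate}
\item[(i)] $(X_f,S)$ is uniquely ergodic;
\item[(ii)] $(X_f,S)$ has at most countably many ergodic invariant measures;
\item[(iii)] $f$ is trivial or almost Toeplitz;
\item[(iv)] $f$ is trivial or a uniform limit of Toeplitz functions from $\cm$;
\item[(v)] $f$ is Weyl RAP.
\end{enumerate}
\end{Th}

\subsubsection{Topological entropy of pretentious functions}
All Furstenberg systems of a pretentious function have zero entropy \cite{FLR}, but its subshift need not. Let $\D(f,\chi\cdot n^{it})<\infty$ with $\chi$ primitive; both $\chi$ and $t$ are determined by $f$. Let $R_P$ be the set of natural numbers with no prime factor $\le P$, and put
$$\Sigma_f=\bigcap_{P\ge1}\ov{\big\{f(n)\ov{\chi(n)}n^{-it}\colon n\in R_P\big\}}.$$
This is a compact subset of $\U$ containing~1. Let $d(f)>0$ be the natural density of $\{n\colon f(n)\ne0\}$.

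\begin{Th}\label{t:entropy}
If $f\in\cm$ is pretentious, then
$$h_{\rm top}(X_f,S)=d(f)\log|\Sigma_f|,$$
where the right side is $+\infty$ if $\Sigma_f$ is infinite. The entropy is zero if and only if $f$ satisfies (b) of Theorem~\ref{t:main}.
\end{Th}

For $f=\mob^2$ we have $\Sigma_f=\{0,1\}$, and we recover Sarnak's value $\frac6{\pi^2}\log2$ \cite{Sa}. A pretentious function with values $\pm1$ is either Toeplitz or has entropy $\log2$, in which case it contains every sign pattern.

\subsection{Moderately and strongly aperiodic functions}
A function $f\in\cm$ is {\em strongly aperiodic} \cite{MRT} if $\inf_{|t|\le X}\D(f,\chi\cdot n^{it};X)\to\infty$ for every $\chi$. For $A>0$, let
$$\Delta_A(f;X)=\frac1{\log\log X}\ \inf_{|t|\le X^A}\ \min_{\substack{\chi\bmod q\\ q\le(\log X)^A}}\D(f,\chi\cdot n^{it};X)^2.$$
An aperiodic $f$ is {\em moderately aperiodic} \cite{KMT} if $\Delta_A(f;X)\to0$ for some $A$. Two questions about this class are left open in \cite{KKL}: whether it contains a function that is not strongly aperiodic, and how it is related to the MRT class of \cite{MRT,GLR}.

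\begin{Th}\label{t:moderate}
If $f\in\cm$ is aperiodic but not strongly aperiodic, then $\limsup_{X\to\infty}\Delta_A(f;X)\ge1/3$ for every $A>0$. Hence every moderately aperiodic function is strongly aperiodic, and no MRT function is moderately aperiodic.\footnote{A footnote in \cite{KMT} says that neither notion implies the other. It matters here that the definition in \cite{KMT,KKL} uses a limit. With a lower limit, MRT functions would qualify.}
\end{Th}

\subsection{Methods and their limits}
The pretentious case uses the Chinese remainder theorem together with a concentration estimate, in the spirit of the rotation trick of \cite{KMPT}. The aperiodic case uses the Tao--Ter\"av\"ainen identity \cite{TT} and the systems of arithmetic progressions with prime steps of Frantzikinakis and Host \cite{FH1}. The new step is Proposition~\ref{p:ergodic}, which concerns the support of such a system rather than its typical points. We find points of the support that resonate with any prescribed frequency. When nilfactors are invisible, we use Riesz products. Otherwise, we twist a periodic point by a central linear sequence.

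We do not prove the Chowla conjecture, nor the conjecture of \cite{FH1} on the uniqueness of Furstenberg systems. We also do not determine the entropy of non-trivial aperiodic functions, and the constant in Corollary~\ref{c:liouville} is ineffective.

\section{Trivial and almost Toeplitz functions}\label{s:regular}
We will use the classical mean value theorem for non-negative $g\in\cm$ (see \cite[Chapter~6]{El}):
\beq\label{e:mean}
M(g)=\prod_p\Big(1-\frac1p\Big)\sum_{k\ge0}\frac{g(p^k)}{p^k}.
\eeq
In particular, $M(|f|^s)>0$ for every non-trivial $f$ and every $s>0$.

For $y\in\U^{\Z}$, write $A_{H,\theta}(y)=\frac1H\sum_{h=1}^Hy_he(h\theta)$, and let
$$b_H(\theta)=\max_{y\in X_f}|A_{H,\theta}(y)|=\limsup_{m\to\infty}|A_{H,\theta}(S^mf)|.$$
Cutting a long interval into blocks of length $H$, we see that
$$\limsup_{L\to\infty}\sup_m|A_{L,\theta}(S^mf)|\le b_H(\theta)\le\sup_m|A_{H,\theta}(S^mf)|.$$
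So the limit defining $\beta_f$ exists, and
\beq\label{e:bH}
\beta_f(\theta)=\lim_{H\to\infty}b_H(\theta)=\inf_{H\ge1}b_H(\theta).
\eeq
Since $(m+h)^{it}-m^{it}\to0$ as $m\to\infty$, we also have
\beq\label{e:twist}
\bS\cdot X_f=\bS\cdot X_g\ \text{ and }\ \beta_f=\beta_g\quad\text{whenever }f=n^{it}g.
\eeq

Let $g\in\cm$, let $\chi$ be a character modulo $q$, and let $P\ge q$. Define $g_P\in\cm$ by $g_P(p^k)=g(p^k)$ for $p\le P$ and $g_P(p^k)=\chi(p^k)$ for $p>P$. Put
$$\Pi=\prod_{p\le P}p,\qquad E_K=\{n\colon p^K|n\text{ for some }p\le P\}.$$
The set $E_K$ is $\Pi^K$-periodic, and its density tends to zero as $K\to\infty$.

\begin{Lemma}\label{l:regular}
\begin{enumerate}
\item[(a)] If $f$ is trivial, then $|f|$ has uniform mean zero.
\item[(b)] For $n\notin E_K$, the value $g_P(n)$ depends only on $n$ modulo $q\Pi^K$. Hence $g_P$ is Toeplitz and Weyl RAP.
\item[(c)] If \eqref{e:AT} holds, then $g_P\to g$ uniformly, so $g$ is Weyl RAP.
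\item[(d)] If $f$ is Weyl RAP, then $X_f$ is uniquely ergodic. Moreover, $f(n)e(n\theta)$ has a uniform mean for every $\theta$, and this mean is zero for irrational $\theta$.
\end{enumerate}
\end{Lemma}
\begin{proof}
(a) We have $|f(n)|\le\prod_{p\le P,\,p\|n}|f(p)|$. The right side is periodic, and its mean $\prod_{p\le P}\big(1-(1-|f(p)|)(p-1)p^{-2}\big)$ tends to zero as $P\to\infty$.

(b) (Cf.\ \cite{KKL}.) Write $n=sn'$, where $n'\in R_P$ and all prime factors of $s$ are at most $P$. Then $g_P(n)=g(s)\chi(n')$. If $n\notin E_K$, then the class of $n$ modulo $q\Pi^K$ determines both $s$ and $n'$ modulo $q$.

(c) All factors lie in $\U$, so $|g(n)-g_P(n)|\le\sum_{p>P}\sup_k|g(p^k)-\chi(p^k)|$.

(d) The claims on $f(n)e(n\theta)$ hold for periodic sequences and pass to the limit. Finite products of shifts of $f$ and $\ov f$ are again Weyl RAP, so they have uniform means. By the Stone--Weierstrass theorem, the Birkhoff averages of any continuous function on $X_f$ converge uniformly to a constant.
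\end{proof}

\section{Pretentious case -- proof of Theorem~\ref{t:entropy}}\label{s:pret}
In this section $f=n^{it}g$, where $\D(g,\chi)<\infty$ and $\chi$ is primitive modulo $q$. Put $u=g\ov\chi$, so that $\Sigma_f=\bigcap_P\ov{u(R_P)}$. By compactness,
\beq\label{e:near}
\sup_{n\in R_P}{\rm dist}(u(n),\Sigma_f)\to0\quad\text{as }P\to\infty.
\eeq

\begin{Lemma}\label{l:sigma}
If $\Sigma_f=\{1\}$, then $g$ is almost Toeplitz.
\end{Lemma}
\begin{proof}
Choose $P\ge q$ with $|u(n)-1|\le1/2$ on $R_P$. On this set the principal logarithm $\Log u(n)$ has modulus at most~1 and imaginary part in $[-\pi/6,\pi/6]$. It is therefore additive on coprime elements of $R_P$. So, for any exponents $k_p\ge1$, all finite sums of the numbers $\Log u(p^{k_p})$, $p>P$, have modulus at most~1. Grouping them by the signs of their real and imaginary parts gives $\sum_{p>P}|\Log u(p^{k_p})|\le4$. Since $|e^w-1|\le|w|$ for $\re w\le0$, and the $k_p$ are arbitrary, \eqref{e:AT} follows.
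\end{proof}

The next result says that the elements of $\Sigma_f$ can be inserted independently at all positions.

\begin{Prop}\label{p:blocks}
For any $H\ge1$ and $c_1,\ldots,c_H\in\Sigma_f$, there are $y\in X_f$ and $z\in\bS$ such that $y_h=z\,c_h\,g(h)$ for $1\le h\le H$.
\end{Prop}
\begin{proof}
By \eqref{e:twist}, we may assume that $f=g$. Fix $0<\vep<1$ and choose $P\ge\max(H,q)$ with
$$\frac1P+\sum_{p>P}\frac{1-\re u(p)}p<\vep.$$
By the definition of $\Sigma_f$, we can choose successively pairwise coprime numbers $d_1,\ldots,d_H\in R_P$ with $|u(d_h)-c_h|<\vep$. Let $Q=qH!\,\Pi\,(d_1\cdots d_H)^2$. The congruences
$$n\equiv0\pmod{qH!\,\Pi},\qquad n+h\equiv d_h\pmod{d_h^2}\quad(1\le h\le H)$$
define a residue class modulo $Q$. For $n$ in this class, write $n+h=h\,d_h\,r_h$. Then $d_hr_h\equiv1\pmod{q\Pi}$ and $\gcd(r_h,d_h)=1$. Moreover, $r_h$ is coprime to $d_{h'}$ for $h'\ne h$, because a common prime factor would exceed $H$ and divide $h-h'$. Thus $r_h$ is the largest divisor of $n+h$ coprime to $Q$, and
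\beq\label{e:factor}
g(n+h)=g(h)\,u(d_h)\,u(r_h).
\eeq

We now show that the numbers $u(r_h)$ are usually close to a common value. Let $\E$ be the average over $n\le X$ in our class, and let $X\to\infty$. For $d$ coprime to $Q$, we have $\E\,1_{d|r_h}=1/d+O_Q(1/X)$. Set
$$a_h=\sum_{p|r_h,\ p\le X^{1/4}}(u(p)-1),\qquad a=\sum_{p\nmid Q,\ p\le X^{1/4}}\frac{u(p)-1}p.$$
For $w\in\U$, we have $|w-e^{w-1}|\le\frac12|w-1|^2\le1-\re w$. Expanding the square gives
$$\E|a_h-a|^2\le\sum_{p>P}\frac{|u(p)-1|^2}p+o(1)\le2\vep+o(1).$$
Comparing the products factor by factor, we also get
$$|u(r_h)-e^{a_h}|\le\sum_{\substack{p|r_h\\p\le X^{1/4}}}(1-\re u(p))+2\sum_{p^2|r_h}1+\sum_{\substack{p|r_h\\p>X^{1/4}}}|u(p)-1|.$$
The first two terms have total average at most $3\vep+o(1)$. The average of the last one is
$$\ll_Q\sum_{X^{1/4}<p\le X+H}\frac{|u(p)-1|}p=o(1),$$
by the Cauchy--Schwarz inequality and the convergence of $\sum_p|u(p)-1|^2/p$.

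Now $\re a_h\le0$ and $-\vep\le\re a\le0$. So, with $z=e^{i\operatorname{Im}a}$, we obtain $\E|u(r_h)-z|\ll\sqrt\vep$ for large $X$, with an absolute constant. By Markov's inequality and \eqref{e:factor}, there are arbitrarily large $n$, each with some $z\in\bS$, such that
$$|g(n+h)-z\,c_h\,g(h)|\ll H\sqrt\vep\qquad(1\le h\le H).$$
Let $\vep\to0$ and pass to a convergent subsequence.
\end{proof}

\begin{Cor}\label{c:pret}
If $\Sigma_f\ne\{1\}$, then $\inf_\theta\beta_f(\theta)>0$, and $f(n)e(n\theta)$ has a uniform mean for no $\theta$.
\end{Cor}
\begin{proof}
Fix $c\in\Sigma_f\setminus\{1\}$ and let $v_h=g(h)e(h\theta)$. For $I\subset\{1,\ldots,H\}$, put
$$\sigma(I)=\frac1H\sum_{h=1}^Hv_h+\frac{c-1}H\sum_{h\in I}v_h.$$
By Proposition~\ref{p:blocks}, $|\sigma(I)|=|A_{H,\theta}(y)|$ for some $y\in X_f$. Selecting $I$ by the sign of the real or imaginary part, we can arrange that $|\sum_{h\in I}v_h|\ge\frac14\sum_{h\le H}|g(h)|$. Hence, for all large $H$ and all $\theta$, some $I$ satisfies
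\beq\label{e:gap}
|\sigma(I)-\sigma(\emptyset)|\ge\kappa:=|c-1|\,M(|g|)/5>0.
\eeq
By \eqref{e:bH}, $\beta_f(\theta)\ge\kappa/2$.

Suppose that $f(n)e(n\theta)$ has uniform mean $\ell$. Then $|\sigma(J)|=|\ell|+o(1)$ as $H\to\infty$, uniformly in $J$. For a random subset $J$ of $I$, the variable $\sigma(J)$ has expectation $(\sigma(I)+\sigma(\emptyset))/2$ and variance at most $1/H$. So $\sigma(I)$, $\sigma(\emptyset)$ and their midpoint all have modulus $|\ell|+o(1)$. By the parallelogram law, this contradicts \eqref{e:gap}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:entropy}]
Let $N(H,\vep)$ be the largest number of blocks of length $H$ in $X_f$ that are $\vep$-separated in the supremum norm. Then
$$h_{\rm top}(X_f,S)=\lim_{\vep\to0}\limsup_{H\to\infty}\frac1H\log N(H,\vep).$$

{\em Lower bound.} Take a finite $\gamma$-separated set $\Sigma'\subset\Sigma_f$ and $\eta>0$. Let $I=\{h\le H\colon|g(h)|\ge\eta\}$. Consider the blocks $(c_hg(h))_{h\le H}$ with $c_h\in\Sigma'$ for $h\in I$ and $c_h=1$ otherwise. There are $|\Sigma'|^{|I|}$ of them, and they are $\gamma\eta$-separated. By Proposition~\ref{p:blocks}, each occurs in $X_f$ after multiplication by some $z\in\bS$. For a proportion $\gg\gamma\eta$ of the blocks, these numbers $z$ lie in a single arc of length $\gamma\eta/2$. Therefore
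$$N(H,\gamma\eta/2)\gg\gamma\eta\,|\Sigma'|^{|I|}.$$
For every $s>0$, we have $\liminf_H|I|/H\ge M(|g|^s)-\eta^s$. By \eqref{e:mean} and dominated convergence, $M(|g|^s)\to d(f)$ as $s\to0$. Letting first $\eta\to0$ and then $s\to0$, we find that the entropy is at least $d(f)\log|\Sigma'|$.

{\em Upper bound.} We may assume that $\Sigma_f$ is finite. Fix $\vep,\delta>0$ and an $\vep$-net in $\U$, of cardinality $C_\vep$. By \eqref{e:near} and \eqref{e:mean}, we can choose $P\ge q$ so that $u(R_P)$ lies within $\vep$ of $\Sigma_f$ and the support of $g_P$ has density at most $d(f)+\delta$. Choose $K$ so that $E_K$ has density at most $\delta$, and put $L=q\Pi^K$.

We have $g(n)=g_P(n)u(n')$, where $n'$ is the largest divisor of $n$ in $R_P$. Fix the class of $m$ modulo $L$. This determines the positions $h\le H$ with $m+h\in E_K$, and there are at most $\delta H+L$ of them. By Lemma~\ref{l:regular}(b), it also determines $g_P(m+h)$ at all other positions, and at most $(d(f)+\delta)H+L$ of these values are non-zero. Taking into account the phase in \eqref{e:twist}, we get
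$$N(H,5\vep)\le C_\vep\cdot L\cdot|\Sigma_f|^{(d(f)+\delta)H+L}\cdot C_\vep^{\,\delta H+L}.$$
Let $H\to\infty$, then $\delta\to0$, and finally $\vep\to0$.

The entropy thus vanishes exactly when $\Sigma_f=\{1\}$. This implies (b) by Lemma~\ref{l:sigma}. Conversely, (b) forces $\beta_f$ to vanish at irrational points, by Lemma~\ref{l:regular} and \eqref{e:twist}. Then $\Sigma_f=\{1\}$ by Corollary~\ref{c:pret}.
\end{proof}

\section{Aperiodic case -- proof of Theorem~\ref{t:main}}\label{s:aper}
\subsection{Arithmetic progressions with prime steps}
We write $\E_p$ and $\E_n$ for the limits, as $N\to\infty$, of the averages over primes $p\le N$ and over integers $1\le n\le N$. We need three known results. In the first two, $(X,\mu,T)$ is an invertible ergodic system and $F_1,\ldots,F_H\in L^\infty(\mu)$.

\medskip\noindent
{\bf (A)} (See \cite{FHK,WZ} and \cite[Section~4]{FH1}. This rests on the Gowers uniformity of the primes, due to Green, Tao and Ziegler.) With $W=\prod_{p<w}p$, all limits below exist and
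$$\E_p\int\prod_{h=1}^HF_h\circ T^{ph}\,d\mu=\lim_{w\to\infty}\frac1{\phi(W)}\sum_{\substack{k\bmod W\\ \gcd(k,W)=1}}\E_n\int\prod_{h=1}^HF_h\circ T^{(Wn+k)h}\,d\mu.$$

\noindent
{\bf (B)} (Host and Kra, see \cite{HK}.) If one of the $F_h$ has zero conditional expectation on every factor that is a nilsystem, then all the limits $\E_n$ in (A) vanish. Hence so does the left side.

\medskip\noindent
{\bf (C)} (See \cite[Sections~4 and~5]{BHK} and \cite[Appendix~B]{FH1}.) Consider an ergodic $s$-step nilsystem, given by the translation by $a\in G$ on $Y=G/\Gamma$ with Haar measure $m$. We may and do assume that $G$ is generated by $a$ and its identity component $G^\circ$. Then the terms $G_j$, $j\ge2$, of the lower central series are closed and connected. Moreover, $\Gamma$ meets each of them, and also $G^\circ$, in a cocompact subgroup. The sequences
\beq\label{e:HP}
h\mapsto g_0\,g_1^{h}\,g_2^{\binom h2}\cdots g_s^{\binom hs},\qquad g_0,g_1\in G,\quad g_j\in G_j\ \ (j\ge2),
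\eeq
form a nilpotent Lie group $\un G\subset G^{\Z}$. Its image $\un Y\subset Y^{\Z}$ is a nilmanifold, on which the $\Z^2$-action generated by the translations by $(a)_h$ and $(a^h)_h$ is ergodic. The Haar measure of $\un Y$ is $\un m=\E_n\,m_n$, where $m_n$ is the image of $m$ under $y\mapsto(a^{nh}y)_{h\in\Z}$.

\begin{Lemma}\label{l:support}
In the setting of (C), the weak limit $\lambda=\E_p\,m_p$ exists. It is a convex combination of the normalized restrictions of $\un m$ to the connected components of $\un Y$. In particular, $\lambda$ is invariant under the identity component $\un G^\circ$, and its support is open in $\un Y$.
\end{Lemma}
\begin{proof}
All $m_n$ are shift invariant. So, by (A), the limits $\lambda$ and $\lambda_{W,k}=\E_n\,m_{Wn+k}$ exist, and $\lambda$ is a limit of convex combinations of the $\lambda_{W,k}$. As $\un Y$ has finitely many components, it suffices to treat $\lambda_{W,k}$.

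This measure is at most $W\un m$, and it is invariant under $(a)_h$ and $(a^{Wh})_h$. Its density is therefore invariant under a finite index subgroup $\Lambda\subset\Z^2$, which we may take to preserve every component. An ergodic action by translations on a nilmanifold is minimal. So $\un Y$ is a finite disjoint union of $\Lambda$-minimal sets. These are open and closed, hence they are the components. Thus $\Lambda$ acts minimally, and so ergodically, on each component, and the density is constant on each of them.
\end{proof}

We will also use the following fact, whose proof is given in the Appendix.

\begin{Lemma}\label{l:periodic}
Periodic sequences are dense in $\un Y$.
\end{Lemma}

\subsection{Resonance at every frequency}

\begin{Prop}\label{p:ergodic}
Let $(X,\mu,T)$ be an invertible ergodic system. Let $F:X\to\U$ be measurable, non-zero in $L^2(\mu)$, and orthogonal to all eigenfunctions whose eigenvalues are roots of unity. Then there are $c>0$ and $Q\in\N$ with the following property. If $\theta\in\R$, $Q|H$ and $b\ge0$ satisfy
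\beq\label{e:hyp}
\E_p\int\big(|B_p|-b\big)^+d\mu=0,\quad\text{where }B_p=\frac1H\sum_{h=1}^He(h\theta)\,F\circ T^{ph},
\eeq
then $b\ge c$.
\end{Prop}
\begin{proof}
It follows from \eqref{e:hyp} that
\beq\label{e:weights}
\Big|\E_p\int V_p\,B_p\,d\mu\Big|\le b\ \E_p\int|V_p|\,d\mu
\eeq
for every uniformly bounded family $(V_p)$ for which both limits exist.

\medskip\noindent
{\bf Case 1.} $F$ has zero conditional expectation on every nilsystem factor.

For $z\in\{1,i\}$, the functions $F_{z,h}=\re(z\,e(h\theta)F)$ have the same property and take values in $[-1,1]$. Consider the Riesz products
$$V_p=\prod_{h=1}^H\big(1+F_{z,h}\circ T^{ph}\big)\ge0.$$
By (B), $\E_p\int V_p\,d\mu=1$. In the expansion of $V_p\cdot(F_{z,h}\circ T^{ph})$, every term other than $F_{z,h}^2\circ T^{ph}$ contains some $F_{z,j}\circ T^{pj}$ to the first power. So (B) and \eqref{e:weights} give
$$\frac1H\sum_{h=1}^H\int F_{z,h}^2\,d\mu=\E_p\int V_p\,\re(zB_p)\,d\mu\le b.$$
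Since $F_{1,h}^2+F_{i,h}^2=|F|^2$, we can take $c=\frac12\|F\|_2^2$ and $Q=1$.

\medskip\noindent
{\bf Case 2.} $F$ has a non-zero conditional expectation on some nilsystem factor.

Choose such a factor $\pi:X\to Y=G/\Gamma$, as in (C), with the least possible step $s\ge1$. Write the conditional expectation as $\varphi\circ\pi$, with $\varphi:Y\to\U$ Borel. We divide the argument into three steps.

(i) {\em Choice of $c$ and $Q$.} Let $Z=G_s$ if $s\ge2$, and $Z=G^\circ$ if $s=1$. This is a connected central subgroup, and the torus $K=Z/(Z\cap\Gamma)$ acts on $Y$. The quotient $Y/K$ is an $(s-1)$-step nilsystem if $s\ge2$, and a finite rotation if $s=1$. In both cases $F$ has zero conditional expectation on it. Hence there is a {\em non-trivial} character $\xi$ of $K$ such that
$$\varphi_\xi(y)=\int_K\varphi(zy)\ov{\xi(z)}\,dz$$
is non-zero in $L^2(m)$. Let $\rho$ be a continuous probability density on $G^\circ$, supported in a small neighbourhood of the identity, and put
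$$\psi(y)=\int_{G^\circ}\varphi_\xi(gy)\rho(g)\,dg.$$
The group $G^\circ$ is transitive on each component of $Y$, so $\psi$ is continuous. If the neighbourhood is small enough, then $\psi$ is close to $\varphi_\xi$ in $L^2(m)$, so $\psi\ne0$. As $Z$ is central, $\psi(zy)=\xi(z)\psi(y)$ for all $z\in Z$.

Let $\lambda$ be as in Lemma~\ref{l:support}. All one-dimensional marginals of the $m_p$, and hence of $\lambda$, are equal to $m$. So the set of $y\in\operatorname{supp}\lambda$ with $\psi(y_0)\ne0$ is non-empty, and it is open in $\un Y$. By Lemma~\ref{l:periodic}, it contains a periodic sequence $y^*$. Let $Q$ be a period of $y^*$. The sequence $(\psi(y^*_h))_h$ is not zero, so for some integer $r$,
\beq\label{e:c}
c:=\Big|\frac1Q\sum_{h=1}^Q\psi(y_h^*)\,e(hr/Q)\Big|>0.
\eeq
None of these choices involves $\theta$, $H$ or $b$.

(ii) {\em A bound on the whole support of $\lambda$.} Assume \eqref{e:hyp}. For a function $\omega$ on $Y$ and $y\in\un Y$, write $B\omega(y)=\frac1H\sum_{h=1}^He(h\theta)\omega(y_h)$. Given $\Psi\in C(\un Y)$, put $V_p(x)=\Psi\big((a^{ph}\pi(x))_h\big)$. This weight is measurable with respect to the factor, so
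$$\int V_p\,B_p\,d\mu=\int\Psi\cdot B\varphi\,dm_p,\qquad\int|V_p|\,d\mu=\int|\Psi|\,dm_p.$$
All marginals are equal to $m$, so we can approximate $\varphi$ in $L^1(m)$ by continuous functions and pass to the limit in the averages over $p$. Then \eqref{e:weights} becomes
$$\Big|\int\Psi\cdot B\varphi\,d\lambda\Big|\le b\int|\Psi|\,d\lambda.$$
As $\Psi$ is arbitrary, $|B\varphi|\le b$ holds $\lambda$-almost everywhere.

For $g\in G^\circ$, the constant sequence $(g)_h$ lies in $\un G^\circ$ and so preserves $\lambda$. Thus the same bound holds with $\varphi(g\,\cdot)$ in place of $\varphi$. The function $\psi$ is an average of such translates with coefficients of modulus one. By Fubini's theorem, $|B\psi|\le b$ almost everywhere. Since $B\psi$ is continuous,
\beq\label{e:every}
|B\psi(y)|\le b\quad\text{for every }y\in\operatorname{supp}\lambda.
\eeq

(iii) {\em The central twist.} As $K$ is connected and $\xi$ is non-trivial, there is $z\in Z$ with $\xi(z)=e(r/Q-\theta)$. The sequence $(z^h)_h$ lies in $\un G^\circ$, so $(z^hy_h^*)_h\in\operatorname{supp}\lambda$. At this point \eqref{e:every} reads
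$$\Big|\frac1H\sum_{h=1}^H\psi(y_h^*)\,e(hr/Q)\Big|\le b.$$
If $Q|H$, then the left side equals $c$, by \eqref{e:c}.
\end{proof}

\subsection{Back to multiplicative functions}
Let $f\in\cm$, and suppose that $\nu=\lim_k\frac1{\log N_k}\sum_{n\le N_k}\frac1n\delta_{S^nf}$ exists for some $N_k\to\infty$. Then $\nu$ is an invariant probability measure on $X_f$. For $y\in\U^{\Z}$, write $D_py=(y_{ph})_{h\in\Z}$. We use two arithmetic results.

\medskip\noindent
{\bf (D)} (\cite[Proposition~C.1]{FLR}, based on \cite{Tao}; see also \cite[Theorem~1.2]{KMT}.) If $f$ is aperiodic, then $(N_k)$ can be chosen so that $\int y_0\ov{y_h}\,d\nu=0$ for all $h\ne0$.

\medskip\noindent
{\bf (E)} (\cite[Theorem~3.6]{TT}, in the form of \cite[Theorem~3.1]{FH2}.) For every monomial $\Phi$ in the coordinates and their conjugates,
$$\lim_{N\to\infty}\frac1{\log\log N}\sum_{p\le N}\frac1p\Big|\int\Phi(D_py)\,d\nu-\int\Phi(f(p)y)\,d\nu\Big|=0.$$
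By uniform approximation, this holds for every $\Phi\in C(\U^{\Z})$.

\begin{Prop}\label{p:aper}
If $f\in\cm$ is aperiodic and non-trivial, then $\inf_\theta\beta_f(\theta)>0$, and $f(n)e(n\theta)$ has a uniform mean for no $\theta$.
\end{Prop}
\begin{proof}
Take $\nu$ as in (D), and set $\Phi_{H,\theta}(y)=\big(|A_{H,\theta}(y)|-b_H(\theta)\big)^+$. Since $|f(p)|\le1$, we have $\Phi_{H,\theta}(f(p)y)=0$ for all $y\in X_f$. So, by (E), the logarithmic average of $\int\Phi_{H,\theta}\circ D_p\,d\nu$ over the primes is zero.

By (A) and uniform approximation, the ordinary average $\E_p\int\Phi_{H,\theta}\circ D_p\,d\mu$ exists for every ergodic component $\mu$ of $\nu$. It then equals the logarithmic one. By dominated convergence, almost every $\mu$ satisfies
\beq\label{e:comp}
\E_p\int\Phi_{H,\theta}\circ D_p\,d\mu=0
\eeq
for all $H$ and all rational $\theta$. As $\Phi_{H,\theta}$ depends continuously on $\theta$ in the supremum norm, \eqref{e:comp} then holds for all $\theta$.

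Let $F(y)=y_0$. By (D), $\int|A_{N,\alpha}|^2d\nu\le1/N$ for every $\alpha$. Apply this to all rational $\alpha$, and use the mean ergodic theorem on each component. It follows that, for almost every $\mu$, the function $F$ is orthogonal in $L^2(\mu)$ to all eigenfunctions whose eigenvalues are roots of unity. Moreover, $\int|F|^2d\nu=M(|f|^2)>0$, so $F\ne0$ in $L^2(\mu)$ for a set of components of positive measure.

Fix a component with all these properties, and take $c$ and $Q$ from Proposition~\ref{p:ergodic}. Now \eqref{e:comp} is \eqref{e:hyp} with $b=b_H(\theta)$. Hence $b_H(\theta)\ge c$ whenever $Q|H$, and \eqref{e:bH} gives $\beta_f(\theta)\ge c$ for all $\theta$.

The ordinary mean of $f(n)e(n\theta)$ is zero, by aperiodicity for rational $\theta$ and by Daboussi's theorem for irrational $\theta$. A uniform mean would also have to be zero, which is impossible as $\beta_f(\theta)>0$.
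\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:main}]
The assertions about cases (a) and (b) follow from Lemma~\ref{l:regular} and \eqref{e:twist}. They show that each of these cases excludes (c). Cases (a) and (b) exclude each other because pretentious functions are non-trivial. Suppose that neither (a) nor (b) holds. If $f$ is aperiodic, apply Proposition~\ref{p:aper}. If $f$ is pretentious, then $\Sigma_f\ne\{1\}$ by Lemma~\ref{l:sigma}, and Corollary~\ref{c:pret} applies.
\end{proof}

\begin{proof}[Proof of Corollaries~\ref{c:liouville} and~\ref{c:halasz}]
By \eqref{e:bH}, Corollary~\ref{c:liouville} holds with $c=\frac12\inf_\theta\beta_f(\theta)$. Part (ii) of Corollary~\ref{c:halasz} is contained in Theorem~\ref{t:main}.

For part (i), the theorem lets us assume that $f=n^{it}g$ with $g$ almost Toeplitz. Then $g$ has uniform mean $M(g)$, which settles the case $t=0$. If $M(g)=0$, then $\beta_f(0)=\beta_g(0)=0$. In the remaining case, fix a large $H$. For large $m$, the average $A_{H,0}(S^mf)$ is close to $m^{it}M(g)$. As $m^{it}$ accumulates at every point of $\bS$, there is no uniform mean.
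\end{proof}

\section{When does $X_f$ carry only one invariant measure?}

\begin{proof}[Proof of Theorem~\ref{t:UE}]
Lemma~\ref{l:regular} gives (iii)$\Rightarrow$(iv) and (v)$\Rightarrow$(i), while (i)$\Rightarrow$(ii) is obvious. By \cite{KKL}, every Toeplitz function in $\cm$ has the form $g_P$, so (iv)$\Rightarrow$(v) also follows from Lemma~\ref{l:regular}. It remains to find uncountably many ergodic measures when (iii) fails. By Theorem~\ref{t:main}, there are two cases.

\medskip\noindent
{\bf Case 1.} $\beta_f(\theta)>0$ for all $\theta$.

Fix $\theta$. On $X_f\times\bS$, consider the map $R(y,z)=(Sy,e(\theta)z)$ and the function $\omega(y,z)=\re(y_0z)$. By \eqref{e:bH}, the maximum of $\frac1H\sum_{h=1}^H\omega\circ R^h$ is at least $\beta_f(\theta)$ for every $H$. So some $R$-invariant measure, and hence some ergodic one $\tau$, satisfies $\int\omega\,d\tau>0$. The projection $\mu$ of $\tau$ to $X_f$ is ergodic. The conditional expectation of $z$ given $y$ is non-zero, and it is an eigenfunction of $(X_f,\mu,S)$ with eigenvalue $e(\theta)$.

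Thus every point of $\bS$ is an eigenvalue of some ergodic measure on $X_f$. Each measure has only countably many eigenvalues, so there are uncountably many ergodic measures.

\medskip\noindent
{\bf Case 2.} $f=n^{it}g$, where $g$ is almost Toeplitz and $t\ne0$.

The function $g$ is Weyl RAP and $M(|g|^2)>0$, so $g$ is not orthogonal to all periodic sequences. Choose a rational $r/Q$ for which $g(n)e(nr/Q)$ has uniform mean $\ell\ne0$. Then
$$\lim_{H\to\infty}A_{H,r/Q}(y)^Q=z^Q\ell^Q\quad\text{for all }z\in\bS\text{ and }y\in zX_g.$$
So the closed invariant sets $X_f\cap zX_g$ are disjoint for distinct values of $z^Q$. All of them are non-empty, since $m^{it}$ accumulates at every $z\in\bS$. Each of them carries an ergodic measure.
\end{proof}

\section{Subclasses of aperiodic functions -- proof of Theorem~\ref{t:moderate}}
We use the triangle inequality for $\D(\cdot,\cdot\,;X)$ and the Vinogradov--Korobov bound\footnote{It follows from the exponential sum estimate in \cite[Theorem~2]{Fo} by splitting into residue classes and summing by parts.}
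\beq\label{e:VK}
|L(\sigma+i\tau,\psi)|\ll\log(2q)+(\log|\tau|)^{2/3}\qquad(\sigma\ge1,\ |\tau|\ge3,\ \psi\bmod q).
\eeq

Since $f$ is not strongly aperiodic, there are a character $\chi_0$, a constant $C$, scales $X_k\to\infty$ and real numbers $|t_k|\le X_k$ with $\D(f,\chi_0\cdot n^{it_k};X_k)\le C$. If a subsequence of $(t_k)$ converged to some $t$, we would get $\D(f,\chi_0\cdot n^{it};X)\le C$ for every $X$, and $f$ would be pretentious. Hence $|t_k|\to\infty$.

As $\Delta_A$ is non-increasing in $A$, we may assume that $A\ge1$. We move down to the scale $Y_k=(|t_k|/2)^{1/A}\le X_k$. Let $|t|\le Y_k^A$, and let $\chi$ have modulus at most $(\log Y_k)^A$. Then $Y_k^A\le|t-t_k|\le3Y_k^A$. By Mertens' theorem and \eqref{e:VK},
\begin{align*}
\D(\chi_0\cdot n^{it_k},\chi\cdot n^{it};Y_k)^2&=\log\frac{\log Y_k}{\big|L\big(1+\frac1{\log Y_k}+i(t-t_k),\chi_0\ov\chi\big)\big|}+O(1)\\
&\ge\tfrac13\log\log Y_k-O_{A,\chi_0}(1).
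\end{align*}
On the other hand, $\D(f,\chi_0\cdot n^{it_k};Y_k)\le C$. The triangle inequality now gives
$$\D(f,\chi\cdot n^{it};Y_k)^2\ge\big(\tfrac13-o(1)\big)\log\log Y_k,$$
uniformly in these $t$ and $\chi$. Thus $\Delta_A(f;Y_k)\ge\frac13-o(1)$. The last assertion of the theorem follows because MRT functions are not strongly aperiodic \cite{MRT,GLR}.\qed

\section{Appendix}
\subsection{Periodic progressions: proof of Lemma~\ref{l:periodic}}
Call $g\in G$ {\em rational} if a positive power of $g$ lies in $\Gamma$. In a nilpotent group with a finite generating set, a subgroup that contains a positive power of each generator has finite index. The group $\Gamma$ is finitely generated. So, if $g_0,\ldots,g_s$ are rational, then $\Gamma$ has finite index in $\Gamma'=\langle\Gamma,g_0,\ldots,g_s\rangle$. In particular, the rational elements form a subgroup of $G$.

Choose a normal subgroup $\Gamma''$ of finite index in $\Gamma'$ with $\Gamma''\subset\Gamma$. Each $\binom hj$ is periodic in $h$ modulo any integer. Hence the sequence \eqref{e:HP} is periodic in the finite group $\Gamma'/\Gamma''$, and its image in $\un Y$ is periodic.

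This image depends continuously on $g_0,\ldots,g_s$. It therefore remains to see that rational elements are dense in $G$ and in each $G_j$, $j\ge2$. For the connected groups $G^\circ$ and $G_j$, this is Malcev's theorem (see \cite[Chapter~10]{HK}). As $aG^\circ$ generates $G/G^\circ$, it suffices to find one rational element in $aG^\circ$.

Since $Y$ has finitely many components, $a^r\in\gamma G^\circ$ for some $r\ge1$ and $\gamma\in\Gamma$. Put $N_1=G^\circ$ and $N_j=G_j$ for $j\ge2$. Each quotient $N_j/N_{j+1}$ is a connected abelian Lie group, hence divisible, and it is central in $G/N_{j+1}$. Suppose that $g\in aG^\circ$ and $g^r=\gamma w$ with $w\in N_j$. Choose $v\in N_j$ with $wv^r\in N_{j+1}$. Then $gv\in aG^\circ$ and $(gv)^r\in\gamma N_{j+1}$. Starting from $g=a$, we reach in $s$ steps an element of $aG^\circ$ whose $r$-th power is $\gamma$.\qed

\end{document}
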